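\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{defn}[subsection]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Ricci curvature, systoles, and codes]
{Positive Ricci curvature, middle-dimensional systoles, and quantum codes}
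\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\ge 10$, we construct metrics on $S^m\times S^m$ with Ricci
curvature at least $2m-1$ and arbitrarily small volume, in which all
non-bounding $m$-cycles, with any coefficients, have arbitrarily large
volume.  In particular, the middle-dimensional systolic inequality fails
modulo~$2$ even in positive Ricci curvature, and the Bonnet--Myers bound
on the $1$-systole does not extend to higher systoles.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $(X,g)$ be a closed Riemannian manifold of dimension $n$.  We will
work with a version of M.~Berger's systoles \cite{Ber} that takes all
coefficient groups into account.

\begin{defn} \label{def:systole}
The {\it size} of a piecewise smooth singular $j$-cycle is the
$j$-dimensional Hausdorff measure of its support.  The {\it $j$-systole},
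$\sys_j(g)$, is the infimum of the sizes of the cycles that are non-zero
in $H_j(X;G)$, where $G$ runs through all abelian groups.
\end{defn}

A lower bound for $\sys_j(g)$ is thus a lower bound for the usual systoles
over $\Z$ and over $\Z_2$.

Suppose that $\Ric_g\ge n-1$.  Bishop's theorem bounds the volume of $X$.
The Bonnet--Myers theorem bounds its diameter, and gives
$\sys_1(g)\le 2\pi$ whenever $H_1(X)\ne 0$.  Does the curvature also
constrain the systoles in between?  In particular, if $n=2m$ and
$H_m(X)\ne 0$, is there a constant $C$ such that
\begin{equation} \label{eq:question}
\sys_m^2(g)\le C\cdot\vol_{2m}(g)
\quad\text{for all metrics $g$ on $X$ with $\Ric_g>0$?}
\end{equation}

Without the curvature hypothesis, the failure of such an inequality is
known as systolic freedom.  Over $\Z$, it was discovered by M.~Gromov
\cite{G2}, and established in great generality by I.~Babenko, M.~Katz, and
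A.~Suciu \cite{BaK}, \cite{BKS}, \cite{KS1}, \cite{KS2}.  It even occurs
among homogeneous metrics \cite{K}.  These arguments depend on orientations,
and Gromov conjectured that the inequalities would hold modulo $2$ (see
\cite{KS1}, Remark~1.3).  M.~Freedman \cite{F} disproved this on
$S^2\times S^1$ and $S^2\times S^2$, starting from hyperbolic surfaces with a
spectral gap.  Later examples, of growing topological complexity, come from
quantum codes \cite{FH} and from octonionic hyperbolic manifolds \cite{FL}.
All three constructions are built on expansion, whereas non-negative Ricci
curvature forces volume doubling.  In the opposite direction, positive
curvature does bound certain higher systoles under suitable
hypotheses; see \cite{BBN}, \cite{CH}, \cite{St}.

We show that both questions have a negative answer, already on a product
of two spheres.  (Theorem~\ref{thm:general} is a quantitative version for
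connected sums of such products, and treats all degrees at once.)

\begin{thm} \label{thm:main}
Let $X=S^m\times S^m$.
\begin{enumerate}
\item If $m\ge 8$, no constant $C$ satisfies \eqref{eq:question}.
\item If $m\ge 10$, then for every $A>0$ there is a smooth metric $g$ on
$X$ with
\[
\Ric_g\ge 2m-1,\qquad \vol_{2m}(g)\le 1/A,\qquad \sys_m(g)\ge A.
\]
Moreover, a piecewise smooth map from a finite $m$-complex to $(X,g)$ is
null-homotopic as soon as its image has $m$-volume less than $A$.
\end{enumerate}
\end{thm}

By Gromov's stable systolic inequality (see \cite{G2}, \cite{KS1}), the
stable $m$-systole of the metrics in (2) tends to $0$, while their systole
tends to $\infty$.

The idea is that a Ricci lower bound leaves much freedom along a set of
codimension~$3$.  We start from the product of a large sphere $S^D$ with a
small sphere $S^4$, and let the small factor shrink to a point along a thin
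tube about a domain $U$ in a great sphere $S^{D-3}$.  This can be done in
positive Ricci curvature, with estimates that depend only on the local
geometry of $U$.  For the domains we use, the diffeomorphism type of the
result is determined by the homotopy type of $U$, while its systoles are
governed by the sizes of the cycles and cocycles of $U$.  We choose $U$ to be
homotopy equivalent to a sphere, with a quantum code as its chain complex.

Our algebraic tool is the lifted product code of P.~Panteleev and
G.~Kalachev \cite{PK}; see also \cite{HHO}.  We need a variant which is
defined over $\Z$, has the homology of a sphere, and works for all
coefficients, so we give a complete construction.  The passage from codes to
manifolds is due to Freedman and M.~Hastings \cite{FH}, and codes that are
local in a Euclidean box, with nearly optimal distance, were found in
\cite{P}, \cite{LWH}.  Our geometric tool is a surgery modeled on the
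Riemannian Schwarzschild metric.  Its prototype, in which $U$ is replaced by a
finite set, is the construction of J.-P.~Sha and D.~Yang \cite{SY}; compare
\cite{HNW}.  That the manifolds considered here carry some metric of positive
Ricci curvature is known from \cite{SY}, \cite{W}.

The method does not decide \eqref{eq:question} for $2\le m\le 7$.  It also
uses collapse in an essential way, and says nothing about metrics with
$\Ric\ge n-1$ and volume bounded below.

The remaining sections are organized in this way:

\begin{itemize}
\item In section~\ref{sec:codes}, we state the general theorem, and build
chain complexes, local in a box, all of whose non-trivial cycles and
cocycles are large.
\item In section~\ref{sec:domains}, we realize these complexes by
Euclidean domains of bounded geometry.
\item In section~\ref{sec:ricci}, we perform the surgery along such a
domain, and estimate the Ricci curvature.
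\item In section~\ref{sec:systoles}, we identify the resulting manifold
and bound its systoles, by linking and by slicing.
\end{itemize}

\section{Systolic freedom and local chain complexes}
\label{sec:codes}

Theorem~\ref{thm:main} will be deduced from the following statement.

\begin{thm} \label{thm:general}
Let $X$ be a connected sum of finitely many products
$S^{a_i}\times S^{n-a_i}$, where $8\le a_i\le n/2$.  There is a constant
$c>0$ such that, for every large integer $L$, the manifold $X$ carries a
smooth metric $g_L$ with $\Ric_{g_L}\ge n-1$ and
\begin{equation} \label{eq:general}
\vol_n(g_L)\le \frac{1}{c\,L^{4}},\qquad
\sys_j(g_L)\ge c\,\frac{L^{\,n-9-j}}{\log^6 L}\quad\text{for } 0<j<n.
\end{equation}
\end{thm}

In particular, if all $a_i\ge 10$, then all the systoles tend to infinity
together.  The proof is completed in section~\ref{sec:systoles}.  We begin
with its algebraic counterpart.

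\begin{defn} \label{def:local}
Let $C$ be a finite chain complex of free abelian groups, with a chosen
basis whose elements we call {\it cells}.  The {\it weight} $|z|$ of a chain
in $C\otimes G$, or of a cochain in $\operatorname{Hom}(C,G)$, is the number
of its non-zero coordinates.  The {\it distance} $\dist(C)$ is the least
weight of a cycle or cocycle with non-zero class, over all degrees and all
abelian groups $G$.

We say that $C$ is {\it $b$-local} in a box $B\subset\Z^d$ if each cell has
a position in $B$, at most $b$ cells share a position, the entries of
$\partial$ are at most $b$ in absolute value, and non-zero entries occur only
between cells at distance at most $b$.
\end{defn}

\begin{prop} \label{prop:code}
Let $d\ge 3$.  There is a constant $b$ such that, for all large $L$, there is
a complex $C=(C_2\to C_1\to C_0)$ which is $b$-local in $[0,bL]^d$, and
satisfies
\[
H_0(C)=H_2(C)=0,\qquad H_1(C)=\Z,\qquad
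\dist(C)\ge \frac{L^{d-2}}{b\log^6L}.
\]
\end{prop}

Choose distinct primes $L_1,\dots,L_{d-2}$ in $[L,2L]$.  Let $\Gamma$ be the
product of the cyclic groups $\langle x_j\rangle$ of order $L_j$.  It is cyclic,
of order $\ell\ge L^{d-2}$, with generator $x=x_1\cdots x_{d-2}$.  Set
\[
\Lambda=\Z[\Gamma],\qquad q=\lceil\log^2\ell\rceil,\qquad s=2q+1,\qquad
w=\lfloor q^{4/5}\rfloor .
\]
Free $\Lambda$-modules carry their standard $\Z$-bases, and transposes are taken
in these bases.  We write $u\mapsto\bar u$ for the augmentation
$\Lambda\to\Z$, and put $\nu=1+x+\dots+x^{\ell-1}$.  Throughout, $L$ is large.

\begin{lem} \label{lem:small}
There are $q\times s$ matrices $F_1$, $F_2$, with entries in $\{0,1,2\}$,
such that:
\begin{enumerate}
\item The map $(F_1,F_2):\Z^s\to\Z^{2q}$ is onto, and its kernel is generated
by a vector $\kappa$ with last coordinate $1$.
\item Over every abelian group, each $F_i^{\top}$ is injective, and every
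non-zero vector in $\ker F_i$ or in $\operatorname{im}F_i^{\top}$ has weight
greater than $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B_1$ be a uniformly random $q\times(q+1)$ matrix of zeros and ones.  Put
$B_2=B_1+[\,I\,|\,0\,]$ and $F_i=[\,I\,|\,B_i\,]$.  Subtracting $F_1$ from
$F_2$ gives (1), and $F_i^\top$ is clearly injective.

The image of $F_i^\top$ is the kernel of $[\,B_i^\top\,|-I\,]$.  So it
suffices to arrange that any $w$ columns of each of the four matrices
$[\,I\,|\,B_i\,]$, $[\,B_i^\top\,|-I\,]$ are independent modulo every prime.
Indeed, such columns define a split injection over $\Z$, hence an injection
over every group.

Fix a matrix, $w$ of its columns, and a prime $p$.  Discard the chosen columns
that belong to the identity block, together with the rows they meet.  The
remaining columns are independent random vectors, each uniform on a translate
of a cube $\{0,1\}^{q'}$, with $q'\ge q-w$.  A subspace of $\mathbb F_p^{q'}$ of
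dimension at most $w$ contains at most $2^w$ points of such a cube.  Thus the
probability of a dependence is at most $w2^{2w-q}$.  The $w\times w$ minors are
at most $(2w)^w$ in absolute value, so independence modulo $2$ implies
independence modulo all primes $p>(2w)^w$.  The total probability of failure is
therefore at most $4s^w(2w)^w\,w2^{2w-q}<1$.
\end{proof}

The next lemma combines random Cayley graphs \cite{AR} with expander
codes \cite{SS}.

\begin{lem} \label{lem:expand}
There are $\gamma_1,\dots,\gamma_s\in\Gamma$ such that the map
\[
A=\bigl(F_1,\;F_2\diag(\gamma_1,\dots,\gamma_s)\bigr):\Lambda^s\to\Lambda^{2q}
\]
has the following property.  For $\Phi=A$ or $\Phi=A^\top$, and over any
abelian group,
\begin{equation} \label{eq:expand}
|u|\le \frac{\ell}{2s}\quad\Longrightarrow\quad |u|\le s\,|\Phi u|.
\end{equation}
\end{lem}

\begin{proof}
Choose the $\gamma_i$ uniformly and independently.  By Hoeffding's inequality,
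the probability that $|\sum_i\chi(\gamma_i)|>w/4$ for some non-trivial
character $\chi$ is at most $4\ell\exp(-w^2/128s)<1$.  Fix a choice for which
this does not happen.  Form the bipartite graph on $\Gamma\sqcup\Gamma$ whose
edge $(\gamma,i)$ joins $\gamma$ on the left to $\gamma_i\gamma$ on the right.
The singular values of its biadjacency matrix are the absolute values of these
character sums.  Hence a set $S$ of at most $\ell/s$ vertices spans at most
\begin{equation} \label{eq:mixing}
\frac{s|S|^2}{4\ell}+\frac w4\cdot\frac{|S|}2\le \frac{w|S|}4
\end{equation}
edges.  A vector $u$ in the domain of $A$ is a function on the edges, and $A$
applies $F_1$ at each left vertex and $F_2$ at each right vertex.

For $\Phi=A$, let $S$ be the set of endpoints of the support of $u$.  Then
$|u|\le w|S|/4$ by \eqref{eq:mixing}, so at least half of the vertices of $S$
meet at most $w$ edges of the support.  By Lemma~\ref{lem:small}, $Au$ is
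non-zero at each of them.  Thus $|Au|\ge |S|/2\ge |u|/s$.

For $\Phi=A^\top$, let $S$ be the set of vertices at which $u\ne0$.  Each of
them contributes non-zero values to more than $w$ edges.  Cancellation can only
occur on the edges spanned by $S$.  Thus
$|A^\top u|\ge w|S|-w|S|/2\ge |u|/s$.
\end{proof}

For a map $A:E\to E'$ of free $\Lambda$-modules, let $C(A)$ be the complex
\begin{equation} \label{eq:lifted}
\begin{gathered}
E\xrightarrow{\ \partial_2\ }E\oplus E'\xrightarrow{\ \partial_1\ }E',\\
\partial_2h=\bigl((1-x)h,\,Ah\bigr),\qquad \partial_1(u,v)=Au-(1-x)v.
\end{gathered}
\end{equation}
The distance estimate below is the argument of \cite{PK}.

\begin{lem} \label{lem:distance}
For $A$ as in Lemma~\ref{lem:expand}, the complex $C(A)$ has $H_0=0$,
$H_1=\Z$, and $H_2=\Z\cdot\nu\kappa$.  Over any group, a $1$-cycle or
$1$-cocycle of weight at most $\mu=\ell/6s^2$ has zero class.
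\end{lem}

\begin{proof}
We have $\bar A=(F_1,F_2)$, so $H_0=\coker\bar A=0$ and $H_2=\nu\ker\bar A$.
The map $(u,v)\mapsto\bar u$ takes the $1$-cycles onto $\ker\bar A$.  If
$\bar u=0$, write $u=(1-x)h$.  Then $v-Ah$ is $x$-invariant, so it equals
$A\nu h'$ for some $h'$, because $\bar A$ is onto.  Hence
$(u,v)=\partial_2(h+\nu h')$.  This shows that $H_1=\ker\bar A$, over any group.

Let $(u,v)$ be a cycle of weight at most $\mu$, and put
$u_t=(1+x+\dots+x^{t-1})u$.  Then $Au_t=(1-x^t)v$ has weight at most $2\mu$.  We
claim that $|u_t|\le 2s\mu$ for all $t$.  If this holds for $t$, then
$|u_{t+1}|\le 3s\mu=\ell/2s$, and \eqref{eq:expand} gives it for $t+1$.  In
particular, $u_\ell=\nu\bar u$ has weight less than $\ell$.  So $\bar u=0$, and
the cycle bounds.

Now let $(\xi,y)$ be a cocycle of weight at most $\mu$; thus
$A^\top y=-(1-x^{-1})\xi$.  The same induction, with $A^\top$ and $x^{-1}$,
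shows that $\bar y=0$.  If we write $y=-(1-x^{-1})h$, it also shows that
$|h-x^{-t}h|\le 2s\mu$ for all $t$.  Averaging over $t$ gives
\[
\sum_{i=1}^{2q}\frac1\ell\,
\#\{(\gamma,\gamma'):h_i(\gamma)\ne h_i(\gamma')\}\le 2s\mu .
\]
After subtracting a suitable constant from each $h_i$, we may therefore assume
that $|h|\le 2s\mu$.  The vector $\xi-A^\top h$ is $x$-invariant, and has weight
at most $\mu+2s^2\mu<\ell$, so it vanishes.  Thus $(\xi,y)=\partial_1^\top h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:code}]
We make $A$ local by Higman's linearization trick.  The vector $Au$ can be
computed on a row of $s+2q$ registers, as follows.  Load $(u,0,0)$.  Add $F_1$
times the first block to the second block.  Multiply the first block by
$\diag(\gamma_i)$.  Add $F_2$ times the first block to the third block.  Move
the first block to the end of the row, and erase it.  Between loading and
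erasing, we only need steps of three kinds: exchange two neighboring registers,
add a register to its neighbor, or multiply some of the registers by one $x_j$.
This gives a factorization
\[
A=A_\tau\cdots A_1,\qquad A_t:E_{t-1}\to E_t,\qquad \tau=O(s^3+L)=O(L),
\]
into tridiagonal matrices with entries in $\{0,1,x_1,\dots,x_{d-2}\}$.  The
second and third blocks are never added to anything.  Consequently, every entry
of $A_t\cdots A_1$ and of $A_\tau\cdots A_{t+1}$ is an integer multiple of a
single element of $\Gamma$.

Define $A':\bigoplus_{t=0}^{\tau-1}E_t\to\bigoplus_{t=1}^{\tau}E_t$ by
$(A'u)_t=A_tu_{t-1}-u_t$, where $u_\tau=0$.  View $A$ and $A'$ as two-term
complexes.  There are chain maps $\iota:A\to A'$ and $\pi:A'\to A$, given on
domains and on targets by
\begin{align*}
\iota(u)&=(A_t\cdots A_1u)_{0\le t<\tau}, & \iota(v)&=(0,\dots,0,v),\\
\pi\bigl((u_t)\bigr)&=u_0, &
\pi\bigl((v_t)\bigr)&=\sum\nolimits_t A_\tau\cdots A_{t+1}v_t .
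\end{align*}
We have $\pi\iota=\id$.  Both terms of $\ker\pi$ project isomorphically to
$E_1\oplus\dots\oplus E_{\tau-1}$, and there $A'$ is triangular with diagonal
$-1$.  Hence $\iota$ and $\pi$ induce inverse chain homotopy equivalences
between $C(A)$ and $C(A')$.  By the observation on entries, $\pi$ and
$\iota^\top$ multiply weights by at most $s$.  So every $1$-cycle or $1$-cocycle
of $C(A')$ with non-zero class has weight at least $\ell/6s^3$.

The group of $2$-cycles of $C(A')$ is generated by $\iota(\nu\kappa)$, in which
some cell has coefficient $1$.  Let $C$ be obtained by deleting this cell.  This
kills $H_2$, and does not change the image of $\partial_2$.  So $C$ has the
required homology and distance.

Finally, each cell has a label $(\gamma,t,i)$, consisting of a group element
$\gamma=\prod x_j^{e_j}$ with $|e_j|<L_j/2$, a time, and a register.  At most
four cells share a label.  Place the cell at
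$(|e_1|,\dots,|e_{d-2}|,t,i)\in\Z^d$.  Multiplication by $x$ or by $x_j$ changes
each coordinate by at most $1$, and the $A_t$ are tridiagonal.  Thus $C$ is
$b$-local in $[0,bL]^d$, for some $b$ depending only on $d$.
\end{proof}

\section{From chain complexes to Euclidean domains}
\label{sec:domains}

Fix $X$ as in Theorem~\ref{thm:general}, and set
\begin{equation} \label{eq:dims}
d=n-7,\qquad k_i=a_i-5,\qquad\text{so that}\quad k_i\ge3,\quad 2k_i+3\le d.
\end{equation}
From now on, $C$ is a direct sum of copies of the complex of
Proposition~\ref{prop:code}, where the $i$-th copy is shifted to have its
homology in degree $k_i$.  It is again local, and
\begin{equation} \label{eq:dist}
\dist(C)\ge \frac{L^{n-9}}{b\log^6L}.
\end{equation}
The words ``bounded'' and ``uniform,'' and the symbol $O(\cdot)$, refer to
constants independent of $L$.

\begin{defn} \label{def:bounded}
A compact domain $U$ has {\it bounded geometry} if $U=\{\lambda\le 1/2\}$ for a
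smooth function $\lambda$ whose derivatives of each order are bounded, and whose
gradient is bounded away from $0$ on $\{\lambda=1/2\}$.
\end{defn}

\begin{prop} \label{prop:domain}
After multiplying all positions by a constant, there are a polyhedron $K$ and a
domain $U$ of bounded geometry, with $K\subset U\subset\R^d$ contained in a ball
of radius $O(L)$, such that:
\begin{enumerate}
\item $K\simeq\bigvee_i S^{k_i}$, and $U$ deformation retracts onto $K$, moving
points a bounded distance. \label{dom1}
\item There is a chain map $\sigma\mapsto[\sigma]$ from $C$ to the simplicial
chains of $K$ that induces an isomorphism $H_*(C)\to\widetilde H_*(K)$.  Each
$[\sigma]$ lies within a bounded distance of the position of $\sigma$.
\label{dom2}
\item If a cycle of positive degree in $K$, with any coefficients, is supported
in a union of $N$ unit balls, then its class comes from a cycle of $C$ of weight
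$O(N)$. \label{dom3}
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1: the complex.}
A cubulated box $Q$ is collapsible, and the collapses can be performed in order
of decreasing dimension.  Stopping at the right moment, we obtain a contractible
subcomplex $T_j(Q)$ of dimension at most $j$ which contains the
$(j-1)$-skeleton.  Let $T=T_3(B)$, where $B$ is the box in which $C$ is local.
It contains $T_1(Q)$ and $T_2(Q)$ for every box $Q\subset B$.

We attach to $T$ the cells of each summand $C_{k+1}\to C_k\to C_{k-1}$ of $C$.
For a cell of degree $k-1$, attach a sphere $S^{k-1}$ at its position.  For a
cell $\sigma$ of degree $k$, let $Q_\sigma$ be the smallest box containing the
positions of $\sigma$ and of the cells of $\partial\sigma$.  The tree
$T_1(Q_\sigma)$, together with the spheres of $\partial\sigma$, is homotopy
equivalent to a wedge of spheres.  Attach to it a $k$-cell, with the degrees
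prescribed by $\partial\sigma$.  For a cell $\sigma$ of degree $k+1$, let
$Q_\sigma$ be the smallest box containing its position and the boxes of the
cells of $\partial\sigma$.  The union of $T_2(Q_\sigma)$ with those $k$-cells
and their spheres is a $(k-2)$-connected complex of dimension at most $k$.
Since $k\ge3$, its Hurewicz map $\pi_k\to H_k$ is onto.  So we may attach to it
a $(k+1)$-cell with boundary $\partial\sigma$.

To keep the result $K$ simplicial, we subdivide $T$ barycentrically, choose the
attaching maps to be simplicial, and use simplicial mapping cones (\cite{H},
proof of Theorem~2C.5).  Up to translation, only a bounded number of attaching
problems occur, and we solve equal problems in the same way.  Thus each cell
consists of a bounded number of simplices.

Let $[\sigma]$ be the fundamental chain of the piece attached for $\sigma$.  The
cycles $\partial[\sigma]$ and $[\partial\sigma]$ are homologous in a complex
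with no simplices of higher dimension, so they are equal.  Since $T$ is
contractible, for every subcomplex $C'\subset C$ spanned by cells, this chain map
identifies the homology of $C'$ with the reduced homology of the union of $T$
and the cells of $C'$.  In particular $H_*(C)=\widetilde H_*(K)$.  Also, $K/T$ is
a wedge of simply connected complexes with the homology of $S^{k_i}$, so
$K\simeq\bigvee S^{k_i}$.

{\it Step 2: the embedding} (compare \cite{GG}).
Give each vertex $v$ of $K$ a position $p(v)\in\Z^d$: a nearest lattice point if
$v\in T$, and the position of its cell otherwise.  Adjacent vertices have nearby
positions, and a bounded number of vertices share a position.  For a large
constant integer $N_0$, send the vertices one at a time to lattice points of
the cubes $N_0\bigl(p(v)+[0,1)^d\bigr)$, and extend linearly.  There is a bound
$b'$, independent of $N_0$, such that the images of two simplices can meet only
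if the positions of all their vertices are within $b'$ of one another.

When placing $v$, avoid the affine hull of every set of at most $d$ earlier
vertices with positions within $b'$ of $p(v)$.  The number of these hulls is
bounded independently of $N_0$, and each contains at most $N_0^{d-1}$ of the
$N_0^d$ candidates, so this is possible.  By \eqref{eq:dims}, two simplices of
$K$ have at most $d+1$ vertices in all.  If their images meet, these vertices
are affinely independent.  Hence we have an embedding $K\subset\R^d$.

Property (\ref{dom2}) is now clear.  A union of $N$ unit balls meets $O(N)$ of
the attached cells, and these generate a subcomplex $C'$ with $O(N)$ cells.
This gives (\ref{dom3}).

{\it Step 3: the domain.}
The simplices of $K$ are lattice simplices of bounded diameter.  They are
therefore unions of faces of one fixed, locally finite, $\Z^d$-periodic
arrangement of hyperplanes, which we take to include the coordinate
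hyperplanes.  In its barycentric subdivision, $K$ is a full subcomplex.  Let
$\lambda_0$ be the piecewise linear function equal to $0$ at the vertices in $K$
and to $1$ at the other vertices.

A point with $0<\lambda_0<1$ can be written uniquely as
$(1-\lambda_0)p_0+\lambda_0p_1$, where $p_0$ and $p_1$ lie in the smallest
simplex containing it, and $\lambda_0(p_i)=i$.  The vector field $\xi=p_1-p_0$ is
bounded, is uniformly locally Lipschitz on $\{1/8\le\lambda_0\le7/8\}$, and
satisfies $d\lambda_0(\xi)=1$.  Let $\lambda$ be a mollification of $\lambda_0$
at a small uniform scale.  Then $|\lambda-\lambda_0|<1/8$ everywhere, and
$d\lambda(\xi)\ge1/2$ on $\{1/4\le\lambda_0\le3/4\}$.  Thus
$U=\{\lambda\le1/2\}$ has bounded geometry, and meets each segment $[p_0,p_1]$
in an initial interval.  Sliding along these segments gives (\ref{dom1}).
\end{proof}

\section{Surgery along a domain in positive Ricci curvature}
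\label{sec:ricci}

Put $D=d+3$, so that $n=D+4$.  Let $(S^D,g_S)$ be the round sphere of radius
$R\ge1$ in $\R^{D+1}$.  Let $y\in\R^3$ denote the last three coordinates, and let
$S^d=\{y=0\}$.  In this section, $U\subset S^d$ is any domain of bounded
geometry.  Constants may depend on $n$ and on the bounds in
Definition~\ref{def:bounded}, but not on $R$.

\begin{prop} \label{prop:ricci}
There are constants $r,c>0$, a smooth function $\rho$ on $S^D$, a smooth
function $V$ on $[r,\infty)$ with $V(r)=0$, $V'(r)>0$, and $V>0$ on
$(r,\infty)$, and a smooth metric $g$ on the closed $n$-manifold
\begin{equation} \label{eq:M}
M=\{(x,v)\in S^D\times\R^5:\ \rho(x)\ge r,\ |v|^2=V(\rho(x))\},
\end{equation}
with the following properties, where $N_t=\{\rho\le t\}\subset S^D$.
\begin{enumerate}
\item $\Ric_g\ge c/R^2$ and $\vol_n(g)\le R^D/c$. \label{ric1}
\item Each $t\in[r,3r]$ is a regular value of $\rho$.  The set $N_t$ contains the
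$c$-neighborhood of $U$ and deformation retracts onto $U$, while $N_t\setminus U$
deformation retracts onto $\partial N_t$.  The retractions onto $U$ are
restrictions of one map, which is defined on the $c$-neighborhood of $N_{3r}$ and
moves points by at most $1$. \label{ric2}
\item The projection $M\to S^D$ is $1$-Lipschitz.  Over $\{2r\le\rho\le3r\}$, the
map $(\rho,v/|v|)$ to $[2r,3r]\times S^4$ has differential of norm at most $1/c$.
\label{ric3}
\end{enumerate}
\end{prop}

The round metric has curvature of order $R^{-2}$, which is too small to absorb
the errors of a surgery at a uniform scale.  So we first concentrate some Ricci
curvature along $S^d$.  Set
\[
\phi=(1+|y|^2)^{-1/4},\qquad u=\frac{\phi}{D^2},\qquad
\omega=-\frac{D-2}{4}\,u,\qquad \hat g=e^{2(u-\omega)}g_S .
\]
The functions $u$ and $\omega$ have bounded derivatives of each order, and
$\hat g\ge g_S$.  For $\eps>0$, consider the metric
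\begin{equation} \label{eq:g0}
g_0=e^{2u}g_S+\eps^2e^{2\omega}g_{S^4}=e^{2\omega}\bigl(\hat g+\eps^2g_{S^4}\bigr)
\end{equation}
on $S^D\times S^4$.  Directions tangent to $S^D$ will be called horizontal, and
those tangent to $S^4$ vertical.  All our metrics are warped products, so their
Ricci tensors have no mixed terms.

\begin{lem} \label{lem:background}
The horizontal part of $\Ric_{g_0}$ does not depend on $\eps$, and is at least
$\bigl(R^{-2}+\phi^5/8D^2\bigr)\,g_S$.
\end{lem}

\begin{proof}
By the choice of $\omega$, the term $\Hess u$ produced by the conformal change
cancels the one produced by the warping.  What remains is
\[
\Ric_{g_S}-(\Delta u)\,g_S-\frac{D^2-4}{4}\,du\otimes du .
\]
The function $Y=|y|^2$ satisfies $\Delta Y=6-2(D+1)Y/R^2$ and $|dY|^2\le4Y$.
Hence
\[
-\Delta\phi\ge\frac{\phi^5}4-\frac{D+1}{2R^2},\qquad |d\phi|^2\le\frac{\phi^5}4 .
\]
Since $\Ric_{g_S}=(D-1)R^{-2}g_S$, the lemma follows.
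\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ricci}]
{\it Step 1: the distance function.}
For the moment, let $\rho$ be the $\hat g$-distance to $U$; it will be smoothed
in Step~5.  The sphere $S^d$ is totally geodesic, and $U$ has bounded geometry.
So there is a uniform $\delta_0\in(0,1]$ such that points with
$\rho\le\delta_0$ have a unique nearest point in $U$.  On
$\{0<\rho<\delta_0\}$, the function $\rho$ is $C^1$ and piecewise smooth.  On one
piece it is the distance to $S^d$, which has codimension $3$, and on the other
it is the distance to $\partial U$, which has codimension $4$.  By the usual
Jacobi field estimate for tubes, $H=\Hess_{\hat g}\rho$ satisfies, on each piece,
\begin{equation} \label{eq:jet}
|d\rho|=1,\qquad H\nabla\rho=0,\qquad \|\rho H-P\|\le C_0\,\rho .
\end{equation}
Here $C_0$ is uniform, and $P$ is an orthogonal projection of rank $2$ or $3$.
We will use only that $P$ is symmetric and
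\begin{equation} \label{eq:P}
P\nabla\rho=0,\qquad 0\le P\le 1,\qquad 2\le\tr P\le3 .
\end{equation}
For given $\rho$ and $d\rho$, the set of $H$ satisfying \eqref{eq:jet} for some
such $P$ is convex.

{\it Step 2: the metric.}
We will choose first $\delta<\delta_0/2$, and then $r<\delta/10$.  Let
$0\le\chi\le1$ be a smooth function equal to $1$ on $[0,\delta/2]$ and to $0$ on
$[\delta,\infty)$.  Put
\[
\psi(\rho)=\chi(\rho)^2\,(r/\rho)^{1/5},\qquad V=1-\psi,\qquad \eps=10r .
\]
On the part of $M$ where $v\neq0$, which is $\{\rho>r\}\times S^4$, define
\begin{equation} \label{eq:g}
g_1=\hat g+\frac{\psi}{V}\,d\rho^2+\eps^2Vg_{S^4},\qquad
g=e^{2(\omega+\eta\psi)}g_1,\qquad \eta=\frac1{2n}.
\end{equation}
Thus $g=g_0$ for $\rho\ge\delta$.  For $\rho\le\delta/2$, write $\sigma=|v|$.  Then
$\psi=1-\sigma^2$, $\rho=r(1-\sigma^2)^{-5}$, and
\begin{equation} \label{eq:cigar}
\frac{\psi}{V}\,d\rho^2+\eps^2Vg_{S^4}
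=\eps^2\Bigl(\frac{d\sigma^2}{(1-\sigma^2)^{11}}+\sigma^2g_{S^4}\Bigr).
\end{equation}
The right side is a smooth metric on the open unit ball $B^5$.  In this region,
therefore, $g_1$ is the metric induced on the hypersurface
$\{\rho(x)=r(1-|v|^2)^{-5}\}$ of the Riemannian product $S^D\times B^5$.  In
particular, $g$ extends across $v=0$, and it will be smooth once $\rho$ is.

{\it Step 3: curvature formulas.}
Let $r<\rho\le\delta$.  We measure all tensors with $g_1$, and split the tangent
space into three summands: the horizontal directions tangent to the level of
$\rho$, the line of the unit vector $E=\sqrt V\,\nabla\rho$, and the vertical
directions.  On horizontal vectors, $g_1-\hat g=\psi\,E^\flat\otimes E^\flat$.
Write $h=\tr H$.

The horizontal part of $g_1$ is the metric of the graph of a function $z(\rho)$
in $(S^D,\hat g)\times\R$, where $z'=\sqrt{\psi/V}$.  The unit normal of this
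graph is $\sqrt V\,\partial_z-\sqrt\psi\,\nabla\rho$, and its second fundamental
form is $\sqrt\psi\,H\oplus(\sqrt\psi)'$.  On the graph, the warping function
$f=\eps\sqrt V$ satisfies
\[
f^{-1}\Hess f=-\tfrac12(\psi'H\oplus\psi''),\qquad
|df|^2=\tfrac14\eps^2\psi'^2 .
\]
By the Gauss equation and the warped product formulas, the horizontal part of
$\Ric_{g_1}$ is $\Ric_{\hat g}+Q+O(\psi)$, where
\begin{equation} \label{eq:Q}
Q=\Bigl(\psi\,(hH-H^2)+\tfrac52\,\psi'H\Bigr)\oplus
\Bigl(\tfrac12\psi'h+2\psi''\Bigr).
\end{equation}
The vertical part is $g_1$ times
\begin{equation} \label{eq:vert}
\tfrac12\psi''+\tfrac12\psi'h+\frac{3\,(1-\eps^2\psi'^2/4)}{\eps^2V}.
\end{equation}
Moreover,
\begin{equation} \label{eq:hess}
\Hess_{g_1}\psi=V\psi'H\oplus\bigl(V\psi''-\tfrac12\psi'^2\bigr)\oplus
\bigl(-\tfrac12\psi'^2\bigr),\qquad |d\psi|^2=V\psi'^2 .
\end{equation}
Put $e=\psi/\rho+|\psi'|$.  The formulas for the normal, the second fundamental
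form, and $f$ show that $\Hess_{g_1}\omega=\Hess_{\hat g}\omega+O(e)$.  Likewise,
$\Delta\omega$ and $|d\omega|^2$ change by $O(e)$ when $\hat g$ is replaced by
$g_1$.

A conformal factor $e^{2F}$ adds to the Ricci tensor the expression
\[
\Theta(F)=-(n-2)(\Hess F-dF\otimes dF)-\bigl(\Delta F+(n-2)|dF|^2\bigr)g_1 .
\]
We have $\Theta(\omega+\eta\psi)=\Theta(\omega)+\Theta(\eta\psi)+O(e)$.
Comparing with the second expression in \eqref{eq:g0}, we obtain
\begin{align}
\Ric_g&=\Ric_{g_0}+Q+\Theta(\eta\psi)+O(e)
&&\text{horizontally,} \label{eq:hor}\\
\Ric_g&=\Ric_{g_1}+\Theta(\eta\psi)+O(e)+O(1)
&&\text{vertically.} \label{eq:ver}
\end{align}
The implied constants do not depend on $\delta$ or $r$.

{\it Step 4: positivity.}
Suppose first that $\rho\le\delta/2$, and put $\beta=\psi/\rho^2=\psi^{11}/r^2$.
Here
\[
\psi'=-\tfrac15\rho\beta,\qquad \psi''=\tfrac6{25}\beta,\qquad e=O(\rho\beta).
\]
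Substitute \eqref{eq:jet} in \eqref{eq:Q} and \eqref{eq:hess}, and use
\eqref{eq:P}.  Up to errors $O(\rho\beta)$, we find
\begin{align*}
Q&=\beta\,P\bigl(\tr P-\tfrac12-P\bigr)\oplus
\beta\bigl(\tfrac{12}{25}-\tfrac1{10}\tr P\bigr)
\ \ge\ \tfrac9{50}\,\beta\,E^\flat\otimes E^\flat,\\
\Hess\psi&\le\tfrac6{25}\,\beta\,E^\flat\otimes E^\flat,\\
-\Delta\psi&=\beta\Bigl(V\bigl(\tfrac15\tr P-\tfrac6{25}\bigr)
+\tfrac1{10}\psi\Bigr)\ge\tfrac1{10}\beta .
\end{align*}
Also $|d\psi|^2\le\beta/25$.  As $\eta(n-2)\le1/2$, it follows that, up to the
same errors,
\[
\Theta(\eta\psi)\ \ge\ \frac{\beta}{25n}\,g_1
-\frac{3}{25}\,\beta\,E^\flat\otimes E^\flat .
\]
Since $9/50>3/25$ and $\Ric_{g_0}\ge0$ horizontally, \eqref{eq:hor} gives the
horizontal bound
\[
\Ric_g\ge\Bigl(\frac1{25n}-O(\rho)\Bigr)\beta\,g_1 .
\]

Next, the first two terms of \eqref{eq:vert} add up to at least
$-\frac9{50}\beta-O(\rho\beta)$.  Since $\eps^2\psi'^2/4=\psi^{12}$, the third
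term equals
\[
\frac{3}{100r^2}\bigl(1+\psi+\dots+\psi^{11}\bigr)\ \ge\
\frac3{100r^2}+\frac{33}{100}\,\beta .
\]
So \eqref{eq:ver} gives the vertical bound
\[
\Ric_g\ge\Bigl(\frac{3}{100r^2}-O(1)
+\Bigl(\frac3{20}-O(\rho)\Bigr)\beta\Bigr)g_1 .
\]
Fix $\delta$ so small that both terms $O(\rho)$ are less than $1/50n$.

On $\delta/2\le\rho\le\delta$, the functions $\psi$, $\psi'$, $\psi''$ tend to $0$
uniformly as $r\to0$.  There $|y|\le\rho\le1$, so the horizontal part of
$\Ric_{g_0}$ has a uniform positive lower bound, by Lemma~\ref{lem:background}.
By \eqref{eq:hor}, so does that of $\Ric_g$, for small $r$.  The vertical Ricci
curvature tends to infinity as $r\to0$, uniformly on all of $M$.  We may therefore
fix a uniform $r$ such that
\begin{equation} \label{eq:positive}
\Ric_g\ge c_1\,g\quad\text{for }\rho\le\delta,\qquad
\Ric_g\ge c_1R^{-2}g\quad\text{for }\rho\ge\delta,
\end{equation}
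with a uniform $c_1>0$.

{\it Step 5: smoothing.}
The descriptions of $g_1$ by a hypersurface and by a graph show, through the
Gauss equation, that $\Ric_g$ at $(x,v)$ is a continuous function of $(x,v)$ and
of the $2$-jet of $\rho$ at $x$.  This includes the points where $v=0$.  Let
$\mathcal J$ be the compact set of $2$-jets, at points with $|y|\le1$ and with
value in $[r,\delta]$, which satisfy \eqref{eq:jet} for some $P$ as in
\eqref{eq:P}.  Steps 3 and 4 prove the first inequality of \eqref{eq:positive}
for every jet in $\mathcal J$.  Hence it holds, with $c_1/2$, for all jets with
value in $[r,\delta]$ that are close enough to $\mathcal J$.

Now mollify $\rho$ in charts, and patch with a fixed partition of unity.  The
resulting smooth functions converge to $\rho$ uniformly, and in $C^1$ on
$\{r/2\le\rho\le2\delta\}$.  On this set their Hessians are, up to errors tending
to $0$, averages of the Hessians of $\rho$ at nearby points.  By the convexity
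noted in Step 1, their jets with value in $[r,\delta]$ approach $\mathcal J$.
Replace $\rho$ by a sufficiently close such approximation in \eqref{eq:M} and
\eqref{eq:g}.  Then $g$ is smooth, and satisfies the Ricci bound in (\ref{ric1}).

The volume density of $g_1$ with respect to $\hat g+g_{S^4}$ is
$\eps^4V^2(1+|d\rho|^2\psi/V)^{1/2}\le2\eps^4$.  This gives the volume bound.  The
new function $\rho$ has positive derivative along the shortest segments issuing
from $U$, at distances between $r/2$ and $2\delta$.  Sliding along these segments
gives (\ref{ric2}).  Finally, (\ref{ric3}) is read off from \eqref{eq:g}, since
$V\ge1-2^{-1/5}$ for $\rho\ge2r$.
\end{proof}

\section{Systoles of connected sums of products of spheres}
\label{sec:systoles}

Let $K\subset U\subset\R^d\subset\R^D$ be as in Proposition~\ref{prop:domain}.
Take $R$ to be a large constant multiple of $L$.  View $\R^D$ as a tangent plane
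of the sphere $S^D$ of radius $R$, in such a way that inverse stereographic
projection carries $\R^d$ into $S^d$.  On the ball of radius $R$, this projection
is uniformly bi-Lipschitz, with bounded derivatives of each order.  So we may
regard $U$ as a domain of bounded geometry in $S^d$.  Let $(M,g)$ be given by
Proposition~\ref{prop:ricci}, and write $N=N_r$ and $\Omega=\{\rho\ge r\}$.

\begin{lem} \label{lem:diffeo}
The manifold $M$ is diffeomorphic to $X$.
\end{lem}

\begin{proof}
We have $N\simeq\bigvee S^{k_i}$.  Since $U$ has codimension $3$, the boundary
$\partial N\simeq N\setminus U$ is simply connected.  By \eqref{eq:dims},
$D\ge2k_i+6$.  Represent the wedge summands by disjoint embedded spheres in the
interior of $N$, join them by a tree of arcs, and let $N'$ be a smooth regular
neighborhood of the union.  The inclusion $N'\to N$ is a homotopy equivalence.  By
general position and excision, $N\setminus\operatorname{int}N'$ is a simply
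connected $h$-cobordism, hence a product.  Again by general position, the spheres
and arcs are ambient isotopic in $S^D$ to a standard configuration.  Thus $\Omega$
is the boundary connected sum of the manifolds $B^{k_i+1}\times S^{D-k_i-1}$.

By \eqref{eq:M}, $M$ is the boundary of $\Omega\times B^5$, with corners rounded.
It is therefore the connected sum of the manifolds
$S^{k_i+5}\times S^{D-k_i-1}=S^{a_i}\times S^{n-a_i}$.
\end{proof}

\begin{lem} \label{lem:split}
For $0<j<n$, and with any coefficients,
\begin{equation} \label{eq:split}
H_j(M)\cong H_j(\Omega)\oplus\widetilde H_{j-5}(N).
\end{equation}
The first component of a cycle $z$ is its projection to $\Omega$.  For almost every
$(t,\theta)\in[2r,3r]\times S^4$, the second component is, up to sign, the class in
$N_t\simeq N$ of the projection of the slice $z\cap\{\rho=t,\ v/|v|=\theta\}$.
\end{lem}

\begin{proof}
The projection $M\to\Omega$ has a section $x\mapsto(x,-\sqrt V\theta)$.  The
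complement of its image is $\operatorname{int}\Omega\times\R^4$.  Hence
$H_j(M)=H_j(\Omega)\oplus H_{j-4}(\Omega,\partial\Omega)$, and the second component
is given by transverse intersection with $\{v/|v|=\theta\}$.  Since $j-4<D$, we have
\[
H_{j-4}(\Omega,\partial\Omega)=H_{j-4}(S^D,N)=H_{j-4}(S^D,N_t)
\cong\widetilde H_{j-5}(N_t).
\]
The last map is the boundary operator, which produces the slice.
\end{proof}

We will use the Federer--Fleming deformation in its form for sets, which does not
involve the coefficients; see \cite{G1}, 3.1.A, and \cite{DS}, Proposition~3.1.

\begin{lem} \label{lem:FF}
Fix $\tau>0$.  A piecewise smooth $j$-cycle $z$ in $S^D$, with any coefficients and
$0<j<D$, is homologous in the $\tau$-neighborhood of its support to a cycle
supported in $O(\size z)$ unit balls.
\end{lem}

\begin{proof}
Triangulate $S^D$ by simplices uniformly bi-Lipschitz to a regular simplex of a fixed
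diameter, small compared to $\min(\tau,1)$.  Radial projections from suitably chosen
interior points push the support of $z$ into the $j$-skeleton, and multiply its
$j$-dimensional measure by a bounded factor.  Then $O(\size z)$ of the $j$-simplices
are completely covered.  In each of the others, push the support to the boundary.
The resulting cycle is homologous to a simplicial cycle on the covered simplices.
\end{proof}

\begin{prop} \label{prop:systole}
There is a uniform $c_2>0$ such that $\sys_j(M,g)\ge c_2\dist(C)$ for $0<j<n$.
\end{prop}

\begin{proof}
Let $z$ be a non-bounding $j$-cycle in $M$, with coefficients in $G$.  One of its
components in \eqref{eq:split} is non-zero.  In both cases we apply
Lemma~\ref{lem:FF} with $\tau=c/2$, where $c$ is as in Proposition~\ref{prop:ricci}.

{\it The first component is non-zero.}
Project $z$ to $\Omega$, and deform it.  We obtain a cycle $z'$ in $S^D\setminus K$,
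supported in $O(\size z)$ unit balls.  Since $K\to N$ is a homotopy equivalence,
Alexander duality shows that linking with $z'$ is a non-zero homomorphism
$H_k(K;\Z)\to G$, where $k=D-j-1$.  We represent it by a cocycle of small weight.

For each cell $\sigma$ of $C$, by induction on the degree, let $W(\sigma)$ be the
cone in $\R^D$, with vertex at the position of $\sigma$, over the cycle
$[\sigma]-W(\partial\sigma)$.  Thus
\begin{equation} \label{eq:cone}
\partial W(\sigma)+W(\partial\sigma)=[\sigma],
\end{equation}
and $W(\sigma)$ lies within a bounded distance of the position of $\sigma$.  By a
small rotation, put $z'$ in general position with respect to all these chains.  For
$\sigma$ of degree $k$, define $\xi(\sigma)\in G$ to be the intersection number
$W(\sigma)\cdot z'$.

If $\sigma$ has degree $k+1$, then
$\xi(\partial\sigma)=([\sigma]-\partial W(\sigma))\cdot z'=0$, because $z'$ is a cycle
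that misses $K$.  So $\xi$ is a cocycle of $C$.  If $\alpha$ is an integral $k$-cycle
of $C$, then $\partial W(\alpha)=[\alpha]$ by \eqref{eq:cone}, so $\xi(\alpha)$ is the
linking number of $[\alpha]$ with $z'$.  By
Proposition~\ref{prop:domain}(\ref{dom2}), the class of $\xi$ is non-zero.  Finally,
$\xi(\sigma)=0$ unless the position of $\sigma$ is within a bounded distance of $z'$.
Hence $\dist(C)\le|\xi|=O(\size z)$.

{\it The second component is non-zero.}
Then $j-5$ is one of the $k_i$.  Apply the coarea inequality to the map
$(\rho,v/|v|)$ on the support of $z$.  By Proposition~\ref{prop:ricci}(\ref{ric3}),
there is a slice as in Lemma~\ref{lem:split} whose size is $O(\size z)$.  Project it
to $N_t$ and deform it.  Then retract it to $U$, and from there to $K$.  Both
retractions move points a bounded distance.  We obtain a non-bounding cycle of $K$,
supported in $O(\size z)$ unit balls.  By Proposition~\ref{prop:domain}(\ref{dom3}),
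we again have $\dist(C)=O(\size z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Identify $M$ with $X$ by Lemma~\ref{lem:diffeo}, and set
\[
g_L=\frac{c}{(n-1)R^2}\;g,
\]
with $c$ as in Proposition~\ref{prop:ricci}.  Then $\Ric_{g_L}\ge n-1$ and
$\vol_n(g_L)=O(R^{D-n})=O(L^{-4})$.  The rescaling multiplies $\sys_j$ by a constant
times $L^{-j}$.  Proposition~\ref{prop:systole} and \eqref{eq:dist} now give
\eqref{eq:general}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:general} to $S^m\times S^m$.  We get
\[
\sys_m(g_L)\ge c\,\frac{L^{m-9}}{\log^6L},\qquad
\frac{\sys_m^2(g_L)}{\vol_{2m}(g_L)}\ge c^3\,\frac{L^{2m-14}}{\log^{12}L}.
\]
The second quantity tends to infinity if $m\ge8$, and the first if $m\ge10$.

It remains to prove the assertion about maps.  Let $f:Z\to X$ be a piecewise smooth
map from a finite $m$-complex, and suppose that it is not null-homotopic.  Since $X$
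is $(m-1)$-connected, the Hopf--Whitney theorem gives a class $\alpha\in H^m(X;\Z)$
with $f^*\alpha\ne0$.  As $H_m(Z;\Q/\Z)=\operatorname{Hom}(H^m(Z;\Z),\Q/\Z)$, some
$m$-cycle of $Z$ with coefficients in $\Q/\Z$ pairs non-trivially with $f^*\alpha$.
Its image is a non-bounding cycle supported in $f(Z)$.  Thus $f(Z)$ has $m$-volume at
least $\sys_m(g_L)$.
\end{proof}

\end{document}
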